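\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand\AA{\mathbb{A}}
\newcommand\BB{\mathbb{B}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fU{\mathfrak{U}}
\newcommand\fY{\mathfrak{Y}}
\newcommand\fm{\mathfrak{m}}
\newcommand\gen{\mathrm{gen}}
\newcommand\rmd{\mathrm{d}}
\DeclareMathOperator{\CT}{CT}
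\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\title[Quantum periods and maximal degenerations]{On the quantum periods of Fano orbifolds with a maximal degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mirror Symmetry predicts that the regularised quantum period of a Fano variety is a period of a family of algebraic varieties. We prove this, in every dimension, for Fano varieties with canonical quotient singularities whose anticanonical divisors degenerate maximally. No explicit model and no toric degeneration is needed. The regularised quantum period is the integral of an algebraic function over a compact torus, and hence the diagonal of a rational function.

The theorem applies whenever the anticanonical Calabi--Yau divisors have maximally unipotent monodromy. In particular it applies to every Fano threefold with terminal quotient singularities of indices $r_i$ and Picard rank $\rho$ that has an anticanonical divisor with isolated singularities and satisfies $\rho+\sum(r_i-1)\le 17$.
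\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The programme of Coates, Corti, Galkin, Golyshev and Kasprzyk \cite{CCGGK} for classifying Fano varieties rests on one prediction: the \emph{regularised quantum period} $\widehat G_X$, a generating series of Gromov--Witten invariants of $X$, is a period of a pencil of algebraic varieties. Oneto and Petracci \cite{OP} tested this on del~Pezzo surfaces with $\frac13(1,1)$ points. They worked family by family from explicit models, and their method stops where no model is known. The varieties that the programme ultimately aims at, terminal Fano threefolds and Fano manifolds of higher dimension, are not classified. For them one needs an argument that uses no model.

In this paper we give such an argument. Let $X$ be a Fano $n$-fold with canonical quotient singularities; this is exactly the case in which the quantum period has no twisted-sector parameters. Suppose that $X$ has a \emph{maximal degeneration}, that is, a degeneration to a Fano variety with a log canonical anticanonical divisor that has a zero-dimensional stratum. We prove (Theorem~\ref{thm:main}) that
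\[
\widehat G_X(t)=\Big(\frac1{2\pi \mathrm i}\Big)^n\oint \frac{B(y)}{1-tW(y)}\,\frac{\rmd y_1}{y_1}\wedge\dots\wedge\frac{\rmd y_n}{y_n}
\]
for two \emph{algebraic} functions $B$ and $W$. A maximal degeneration exists as soon as the anticanonical divisors have a large complex structure limit (Theorem~\ref{thm:monodromy}). For threefolds this follows from a numerical inequality (Theorem~\ref{thm:threefolds}).

The closest earlier results are the following. Tonkonog \cite{Ton} showed that $\widehat G_X$ is the classical period of a Laurent polynomial if $X$ is smooth and contains a monotone Lagrangian torus. Mandel \cite{Man} interpreted the coefficients of $\widehat G_X$ as counts of curves and related them to theta functions. For smooth $X$ with a suitable anticanonical divisor, Johnston expressed $\widehat G_X$ through the intrinsic mirror algebra of Gross and Siebert \cite[Theorem 1.1]{J1}, and then as the constant term series of a formal power series \cite[Corollary 1.7]{J2}. These last statements are formal, and do not assert that $\widehat G_X$ is a period of an algebraic family.

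Our proof counts non-archimedean discs with a toric boundary condition. This idea is due to Keel and Yu \cite{KY} and to Keel, White and Yu \cite{KWY}. The resulting series $\vartheta_p$ play the role of the broken line expansions of \cite{GHK,GS}, and their multiplication rule is the one familiar from those works. We construct them from scratch, because our central fibre is singular in its interior and has to be compared with the general fibre. Algebraicity comes from a further property: the Jacobian of $n$ theta series is again a finite combination of theta series.

We do not treat non-canonical singularities, such as $\frac13(1,1)$, or varieties with no anticanonical divisor.

\subsection*{Highlights}
\begin{itemize}
\item Lemma~\ref{lem:notwig} is a short residue computation. It supplies all the compactness that we need.
\item Proposition~\ref{prop:linear} writes the mirror potential of $X$ in terms of the theta series of the singular central fibre.
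\item Proposition~\ref{prop:jacobian} is the statement about Jacobians.
\end{itemize}

\subsection*{Plan of the paper}
Section~\ref{sec:background} contains the definitions and the main statements. In Section~\ref{sec:count} we express the quantum period as a count of rational curves. Section~\ref{sec:arcs} builds finite-dimensional local models for such curves. In Section~\ref{sec:discs} we construct spaces of discs, and in Section~\ref{sec:theta} we study the series that count them. The main results are deduced in Section~\ref{sec:results}.

\subsection*{Conventions}
Varieties are defined over $\CC$ unless another field is named. If $X$ has quotient singularities, $\cX$ is the well-formed orbifold with coarse space $X$. Singularities of pairs are as in \cite{K2}. The degree of a curve in a Fano variety is its anticanonical degree. We write $\CT$ for the constant term of a Laurent series and $z$ for the coordinate on $\AA^1\subset\PP^1$.

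\section{Background}\label{sec:background}

\subsection{Quantum periods}
Let $X$ be a Fano variety of dimension $n$ with canonical quotient singularities. No twisted sector of $\cX$ has age less than $1$, so the regularised quantum period of \cite[\S3.3]{OP} is the power series
\[
\widehat G_X(t)=1+\sum_{\delta\ge2}\delta!\,t^\delta\sum_{-K_X\cdot d=\delta}\big\langle \phi_{\mathrm{vol}}\,\psi^{\delta-2}\big\rangle_{0,1,d},
\]
where $\phi_{\mathrm{vol}}$ is the class of a point. It is invariant under deformations of $\cX$. The weakest form of the mirror prediction is as follows.

\begin{conjecture}[cf.\ \cite{CCGGK}]\label{conj:period}
$\widehat G_X$ is a period of a one-parameter family of algebraic varieties.
\end{conjecture}

\subsection{Mirror Symmetry for maximal degenerations}

\begin{definition}\label{def:maximal}
A \emph{maximal degeneration} of $X$ is a flat projective morphism $\fY\to T$ with connected normal fibres over a smooth pointed curve $(T,0)$, together with a reduced, $\QQ$-Cartier, relatively ample divisor $\fD$ containing no fibre, such that $K_{\fY/T}+\fD\sim0$ and:
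\begin{itemize}
\item[(i)] every fibre $(Y_\tau,D_\tau)$ is log canonical, and $Y_\tau$ is klt;
\item[(ii)] for $\tau\neq0$, $Y_\tau$ is the coarse space of a well-formed orbifold deformation equivalent to $\cX$;
\item[(iii)] on some log resolution of the central fibre $(Y,D)$, there are $n$ divisors of log discrepancy zero that meet in a point.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
Let $X$ be a Fano $n$-fold with canonical quotient singularities that has a maximal degeneration. Then there are an integer $r\ge1$ and power series $A,B\in\ZZ[\![y_1,\dots,y_n]\!]$, algebraic over $\QQ(y_1,\dots,y_n)$ and with $B(0)=1$, such that
\[
\widehat G_X(t)=\sum_{\delta\ge0}\CT\big(B\,W^\delta\big)\,t^\delta,\qquad W=\frac{A}{(y_1\cdots y_n)^r}.
\]
\end{theorem}

\begin{corollary}\label{cor:period}
Conjecture~\ref{conj:period} holds for such $X$. More precisely, there are a smooth affine $n$-fold $V$, a regular function $W$ and an algebraic volume form $\omega$ on $V$, and a real $n$-torus $\Gamma\subset V$, such that for small $t$
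\[
\widehat G_X(t)=\Big(\frac1{2\pi\mathrm i}\Big)^n\int_\Gamma\frac{\omega}{1-tW}.
\]
Moreover, $\widehat G_X$ is the diagonal of a rational function.
\end{corollary}

The next two results produce maximal degenerations.

\begin{theorem}\label{thm:monodromy}
Let $n\ge2$. Suppose that $\cX$ is deformation equivalent to the fibres of a family of Fano orbifolds over a punctured curve $T\smallsetminus\{0\}$, equipped with anticanonical divisors $S_\tau$ such that the pairs $(X_\tau,S_\tau)$ are plt. Suppose that the monodromy around $0$, acting on $H^{n-1}$ of a resolution of $S_\tau$, has a Jordan block of size $n$. Then $X$ has a maximal degeneration.
\end{theorem}

\begin{theorem}\label{thm:threefolds}
Let $X$ be a Fano threefold of Picard rank $\rho$ with terminal quotient singularities of indices $r_1,\dots,r_k$. Suppose that some member of $|-K_X|$ has isolated singularities, and that
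\[
\rho+\sum_{i=1}^k(r_i-1)\le17.
\]
Then $X$ has a maximal degeneration, so Theorem~\ref{thm:main} and Corollary~\ref{cor:period} apply to $X$.
\end{theorem}

\section{The quantum period as a count of curves}\label{sec:count}

In this section $X$ is Fano with canonical quotient singularities, $D\in|-K_X|$ is such that $(X,D)$ is log canonical, and $\delta\ge1$ is fixed. We use the standard properties of free curves \cite[II.3]{K1}.

A rational curve $f$ of bounded degree through a general point $x$ lifts to a free curve on a resolution $\widetilde X$. Since $X$ is canonical, $-K_{\widetilde X}\cdot f\le -K_X\cdot f$. This has two consequences. First, the singular locus and the rational curves of degree less than $2$ lie in a proper closed subset $\Xi\subset X$. Second,
\begin{equation}\label{eq:dimbased}
\dim\{f\colon\PP^1\to X \text{ of degree }\delta_0,\ f(\infty)=x\}\le\delta_0\qquad\text{for }\delta_0\le\delta.
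\end{equation}

\begin{lemma}\label{lem:general}
Let $x\in X$ and $a_1,\dots,a_\delta\in\AA^1$ be general. Let $f\colon\PP^1\to X$ satisfy $f(\infty)=x$ and $f^*D\le\sum a_i$.
\begin{itemize}
\item[(i)] We have $f^*D=\sum_{i\in I}a_i$ for a subset $I$, and $f(a_i)\notin\Xi$ for $i\notin I$.
\item[(ii)] Suppose that $f$ lifts to $\cX$. Then $f$ lies in the smooth locus of $X$ and meets any divisor fixed in advance transversally, at general points. It is a reduced isolated point of the space of maps with the same $f(\infty)$ and $f^*D$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ index the support of $f^*D$. Since the points $a_i$ are general, $f$ moves in a family of dimension at least $|I|$ with $f(\infty)$ fixed. Its degree is at most $|I|$. By \eqref{eq:dimbased} both are equalities. So $f^*D=\sum_{i\in I}a_i$, and $f$ is a general member of a family of free curves. For $i\notin I$ the point $a_i$ is independent of $f$, so $f(a_i)$ is general. This proves (i).

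If $f$ lifts to $\cX$, the same count shows that the lift is a general free curve on the smooth stack $\cX$. Such a curve avoids any fixed locus of codimension two and is transverse to any fixed divisor. The last assertion is generic smoothness.
\end{proof}

Let $N_\delta$ be the number of maps $f\colon\PP^1\to\cX$ with $f(\infty)=x$ and $f^*D=\sum_{i=1}^\delta a_i$. For smooth $X$, versions of the next statement are in \cite{Man,J1}.

\begin{proposition}\label{prop:count}
$\widehat G_X(t)=1+\sum_{\delta\ge1}N_\delta\,t^\delta$.
\end{proposition}

\begin{proof}
We use Givental's graph space \cite{Giv}. Let $\cG$ be the stack of unmarked genus-zero stable maps to $\cX\times\PP^1$ of degree $(\delta,1)$ that are graphs near $\infty$ and take the value $x$ there. It has virtual dimension $\delta$. Embed $X$ by $|rD|$, with first coordinate the equation of $rD$. Givental's morphism maps $\cG$ properly to the space of quasimaps. These are the tuples $(P,G_1,\dots,G_N)$ of polynomials of degree at most $r\delta$, with $P$ monic of degree $r\delta$, that satisfy the equations of $X$ and take the value $x$ at $\infty$.

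No non-constant map $\AA^1\to X\smallsetminus D$ of bounded degree passes through $x$. Otherwise there would be a dominant map $V'\times\AA^1\to X\smallsetminus D$ with $\dim V'=n-1$. The $n$-form with divisor $-D$ would pull back to a non-zero regular form with at most a simple pole along $V'\times\{\infty\}$, which is impossible. Hence the only quasimap with $P=z^{r\delta}$ is the constant one. Scaling $z$ contracts the space of quasimaps to this point, so $P$ is a finite map on that space. Therefore $P\colon\cG\to\AA^{r\delta}$ is proper.

Consider the maps in $\cG$ with reducible domain. Their main component has degree $\delta_0$ and carries trees of degrees $\delta_j>0$, with $\delta_0+\sum\delta_j=\delta$. If $\delta_j<2$, the tree is attached at one of the finitely many points where the main component meets $\Xi$. By \eqref{eq:dimbased}, the corresponding quasimaps form a family of dimension at most $\delta_0+\#\{j\mid\delta_j\ge2\}<\delta$.

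For maps with irreducible domain, $P$ lies in the locus $\AA^\delta\subset\AA^{r\delta}$ of $r$th powers. By Lemma~\ref{lem:general} we get $P_*[\cG]^{\mathrm{vir}}=N_\delta[\AA^\delta]$, equivariantly for the scaling action. The fixed locus in $\cG$ is the space of one-pointed stable maps to $\cX$ through $x$. If $\hbar$ is the weight of $\AA^1$, virtual localisation \cite{GP} gives
\[
\frac{N_\delta}{\delta!\,\hbar^\delta}=\sum_{-K_X\cdot d=\delta}\Big\langle\frac{\phi_{\mathrm{vol}}}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,d}.\qedhere
\]
\end{proof}

\section{Configurations of arcs}\label{sec:arcs}

Fix a maximal degeneration, with $T$ affine and $\tau$ a local coordinate at $0$. Put $\fU=\fY\smallsetminus\fD$, with fibres $U_\tau$ and central fibre $U$. Let $\Omega$ be a relative $n$-form with divisor $-\fD$. Since $U_\tau$ is klt and Gorenstein, $\Omega$ is regular on any resolution of $U_\tau$.

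\subsection{Coordinates}

\begin{lemma}\label{lem:coordinates}
There are an integer $r$, functions $g=(u_1,\dots,u_n,w_1,\dots,w_{N-n})$ on $\fU$, polynomials $H,F_1,\dots,F_{N-n}\in\cO(T)[g]$, and a square matrix $C$ of such polynomials, with the following properties.
\begin{itemize}
\item[(i)] $(1:g)$ is an embedding $\fY\to\PP^N_T$ given by sections of $\cO(r\fD)$.
\item[(ii)] $C\cdot\partial F/\partial w=H\cdot\mathrm{Id}$. The polynomial $H$ is divisible by $u_1\cdots u_n$ and is not identically zero on $U$. The open set $\fU^\circ=\fU\cap\{H\ne0\}$ equals $\{F=0,\,H\neq0\}$. In particular $(\tau,u)$ is \'etale on $\fU^\circ$.
\item[(iii)] There is a projective resolution $\widetilde Y\to Y$, an isomorphism over $U^\circ$, whose boundary $\widetilde Y\smallsetminus U^\circ$ is a simple normal crossings divisor. There are $n$ boundary components $E_1,\dots,E_n$ of log discrepancy zero through a point $o$. They have local equations $s_1,\dots,s_n$ obtained from $u_1,\dots,u_n$ by an invertible monomial substitution.
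\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be a monomial valuation with $\QQ$-independent positive weights at the point given by Definition~\ref{def:maximal}(iii). Its value group is isomorphic to $\ZZ^n$ and is generated by the semigroup $v(\cO(U)\smallsetminus0)$. Such a semigroup contains all lattice points in a translate of an $n$-dimensional cone \cite[\S1]{KK}, so it contains a basis $v(u_1),\dots,v(u_n)$. The $u_j$ are algebraically independent, so $u$ is \'etale at the generic point of $U$. Lift the $u_j$ to $\fU$ and take $r$ large to get (i). The Jacobian criterion at the generic point of $U$ gives (ii).

Choose any resolution as in (iii). The valuation $v$ has log discrepancy zero. It is therefore monomial in the boundary components of log discrepancy zero through its centre \cite[\S5]{JM}. There are $n$ of these, because $v$ has rational rank $n$. Each $u_j$ is a unit times a monomial in their local equations. The matrix of exponents is unimodular, since it relates two bases of the value group. So we can absorb the units into the equations.
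\end{proof}

Put $\varrho=\rmd u_1\wedge\dots\wedge\rmd u_n/\Omega$. This is a unit on $\fU^\circ$.

\subsection{Contact orders}
Let $K\supset\CC$ be an algebraically closed field. We use only two kinds of fibre over $K$: the central fibre and the geometric generic fibre. On the latter we also fix a projective resolution that is an isomorphism over $U_\tau^\circ$ and has simple normal crossings boundary.

A loop $\gamma\in U^\circ_\tau\big(K(\!(z)\!)\big)$ extends to an arc on the resolution. Its \emph{contact} $p$ records the connected open stratum containing the centre of the arc, and the orders $p_E>0$ of the arc along the boundary components $E$ through that stratum. We write $p=0$ if the centre lies in $U_\tau^\circ$, and $p=E$ for transverse contact with $E$ alone. The contact determines the order $p(D)$ of $\gamma$ along $D_\tau$, and the order $p(\varphi)$ of any unit $\varphi$ on $U_\tau^\circ$. The largest pole order of the $g_k$ along $\gamma$ is $r\,p(D)$.

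Put $\ld(p)=\sum p_E\ld(E)$, where $\ld(E)=1+\ord_E\Omega\ge0$ is the log discrepancy. If $\ord_ED_\tau=0$ then $\ld(E)\ge1$. We call $E$ \emph{interior} if $\ord_ED_\tau=0$ and $\ld(E)=1$. Let $\Sk$ be the set of contacts on the central fibre with $\ld(p)=0$. Each of them involves at most $n$ components, all with $\ord_ED>0$, so
\begin{equation}\label{eq:growth}
\#\{p\in\Sk\mid r\,p(D)\le e\}=O(e^n).
\end{equation}

\subsection{Finite models}
Fix an integer $h>\deg H+\deg C+\deg F$. A \emph{configuration} consists of a point $\tau\in T(K)$, monic polynomials $P\mid Q$ in $K[z]$, and a loop $\gamma_c\in U_\tau^\circ\big(K(\!(z-c)\!)\big)$ for each root $c$ of $Q$, such that
\[
P\,g(\gamma_c)\in K[\![z-c]\!]^N\qquad\text{and}\qquad \ord_c\big(P^hH(\gamma_c)\big)=\ord_cQ.
\]
Thus $P$ bounds the poles, and $Q$ records where the loops leave $U_\tau^\circ$. Write $G=(G',G'')=(Pu,Pw)$. For $M\ge2$, the \emph{$M$-truncation} of the configuration is
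\[
(\tau,\ P,\ Q,\ G'\bmod Q^{M+1},\ G''\bmod Q^M).
\]
The first part of the next lemma follows Drinfeld \cite{Dri}.

\begin{lemma}\label{lem:model}
Fix $\deg P$ and $\deg Q$.
\begin{itemize}
\item[(i)] The $M$-truncations are the $K$-points of a reduced scheme $Z_M$ of finite type over $\CC$. Given a truncation, each $Q$-adic lift of $G'$ extends to a unique configuration with that truncation. The map $Z_{M+1}\to Z_M$ is an affine bundle.
\item[(ii)] Near any point, $Z_M$ is \'etale locally the fibre product over $T$ of the analogous schemes for the individual roots of $Q$.
\item[(iii)] For $M$ large, the integer $\sum_c\ord_c\varrho(\gamma_c)$ is a locally constant function on $Z_M$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider $\widetilde H=P^hH(G/P)$, $\widetilde F=P^{\deg F}F(G/P)$ and $\Phi=P^{h+1}(CF)(G/P)$. These are polynomials in $(P,G)$. A truncation satisfies the locally closed conditions
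\[
P\mid Q,\qquad \widetilde H=Q\cdot(\text{unit modulo }Q),\qquad \Phi\equiv0\bmod Q^{M+1}.
\]
Conversely, suppose that these hold. The identity $\widetilde H\widetilde F=(\partial\widetilde F/\partial G'')\Phi$ gives $\widetilde F\equiv0\bmod Q^M$. Hence $\partial\Phi/\partial G''\equiv\widetilde H\cdot\mathrm{Id}\bmod Q^M$, and for every $\eta$
\begin{equation}\label{eq:newton}
\frac{\Phi(G',G''+Q^M\eta)}{Q^{M+1}}\equiv\frac{\Phi(G',G'')}{Q^{M+1}}+\frac{\widetilde H}{Q}\,\eta\mod Q.
\end{equation}
By Hensel's lemma the left side vanishes for a unique $Q$-adic $\eta$. This proves (i). Part (ii) is the Chinese remainder theorem.

For (iii), write $\varrho=H_1/H^k$ and $\varrho^{-1}=H_2/H^k$ with $H_1,H_2$ polynomials, and homogenise as above. The total order of $\widetilde H_i$ at the roots of $Q$ is $\dim K[z]/(Q^M,\widetilde H_i)$, so it is upper semicontinuous. The two orders have constant sum, because $H_1H_2=H^{2k}$ on $\fU$. So each is locally constant.
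\end{proof}

For given degrees only finitely many contacts occur, since $p(D)$ and $p(H)$ are bounded. For $M$ large they are determined by the truncation. Indeed, the resolution is the blow-up of an ideal cosupported outside $U^\circ_\tau$, and the order of this ideal along our loops is bounded. From now on $M$ is large, and we write $Z$ for $Z_M$.

Fix $\tau$ and $P$. A \emph{stratum} is the set of truncations with prescribed contact at each root of $P$ and a prescribed list of contacts at the other roots of $Q$. We call these other roots \emph{free points}. A stratum is \emph{good} if $\ld(p_c)=0$ at each root of $P$ and the contact at each free point is transverse to an interior divisor. Define the locally constant function
\[
d_Z=n\big((M+1)\deg Q-\deg P\big)-\sum_c\ord_c\varrho(\gamma_c).
\]

\begin{lemma}\label{lem:dimension}
Every stratum is irreducible of dimension at most $d_Z$. Equality holds if and only if the stratum is good.
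\end{lemma}

\begin{proof}
This is the usual change of variables computation for arcs \cite{DLo}. Consider one root $c$ of $Q$, and put $\ell=(M+1)\ord_cQ$. In local coordinates adapted to the boundary, an arc with contact $p$ is given by $s_E=(z-c)^{p_E}s_E'$, with $s'_E$ a unit. So these arcs are the sections of a smooth $K[\![z-c]\!]$-scheme with irreducible special fibre. On this scheme, the Jacobian determinant of $G'=Pu$ has constant order
\[
\kappa=n\ord_cP+p(\varrho)+\ld(p).
\]
The induced map on jets modulo $(z-c)^\ell$ therefore has a differential with kernel of dimension $\kappa$ everywhere. Its image has dimension $n\ell-\kappa$. By Lemma~\ref{lem:model}(i), $G'$ determines $G''$ up to finitely many choices.

Now sum over $c$ and let the free points move. The stratum is irreducible of dimension
\[
d_Z-\sum_{P(c)=0}\ld(p_c)-\sum_{c\text{ free}}\big(\ld(p_c)-1\big).
\]
At a free point $p_c\neq0$ and $p_c(D)=0$. So $\ld(p_c)\ge1$, with equality exactly for transverse contact with an interior divisor.
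\end{proof}

\subsection{Cycles}\label{sec:cycles}
We now take $P=\prod_{i=1}^k(z-a_i)^{e_i}$ with $e_i\ge1$, and regard $Z$ as a scheme over $T\times\AA^k$.

First take all $e_i=r$. On the geometric generic fibre, consider the configurations with distinct $a_i$ that are transverse to a component of $D_\tau$ at each $a_i$, and transverse to a divisor of $U_\tau$ at each free point. Let $Z_k^\gen$ be their closure in $Z$. It is flat over $T$.

For an interior divisor $E$ of the central fibre, let $\Sigma_E$ be the stratum with $P=1$ and a single free point of contact $E$. Define the \emph{weight} $\wt(E)\in\ZZ_{\ge0}$ to be the multiplicity of $\Sigma_E$ in the fibre of $Z_0^\gen$ over $\tau=0$. The weight of a good stratum of the central fibre is the product of the weights at its free points.

Next let $p_1,\dots,p_k\in\Sk$, with $e_i\ge r\,p_i(D)$. On the central fibre, take the good strata with distinct $a_i$ and contact $p_i$ at $a_i$, and let the $a_i$ vary. Let $Z(p_1,\dots,p_k)$ be the sum of the closures of these loci, each counted with its weight.

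By Lemma~\ref{lem:dimension}, all fibres of these cycles, over $T\times\AA^k$ and $\AA^k$ respectively, have pure dimension $d_Z$, and their components are closures of good strata. The \emph{multiplicity} of such a component is the Samuel multiplicity of the ideal of the fibre, summed with weights. It does not depend on $M$, by Lemma~\ref{lem:model}(i).

Under Lemma~\ref{lem:model}(ii), each of these cycles is locally the product of the corresponding cycles for the individual roots of $Q$. We call this property \emph{factorisation}. In particular, multiplicities are products of local factors.

\section{Discs}\label{sec:discs}

\subsection{The torus chart}
Let $v$ be the valuation from Lemma~\ref{lem:coordinates}. From now on $K$ is the field of series $\sum_{\mu\in\QQ^n}c_\mu x^\mu$ with $c_\mu\in\CC$ that converge for the absolute value
\[
|c\,x^\mu|=\exp\Big(-\sum\mu_jv(u_j)\Big),\qquad c\in\CC^*.
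\]
It is complete and algebraically closed. Let $K^\circ$ be its valuation ring and $\fm$ the maximal ideal. The residue field is $\CC$. The derivations $\partial_j=x_j\,\partial/\partial x_j$ do not increase absolute values, and they map $K^\circ$ into $\fm$. We use rigid analytic geometry over $K$ \cite{BGR}.

Let $\TT$ be the affinoid torus $\{|u_j|=|x_j|\}$. On $\TT$ we have $|s_j|<1$. So expansion in power series at $o$ gives a section $\TT\to U^\circ$ of $u$, which we call the \emph{chart}. On it, every non-zero rational function is a monomial in $u$ times a function congruent to a non-zero constant. After scaling $\Omega$, we have
\begin{equation}\label{eq:omega}
\Omega=(1+\varphi)\,\frac{\rmd u_1}{u_1}\wedge\dots\wedge\frac{\rmd u_n}{u_n}\quad\text{on }\TT,\qquad\|\varphi\|<1.
\end{equation}
Since $(\tau,u)$ is \'etale, the chart extends to a section $\TT\to U^\circ_\tau$ for $|\tau|\le\varepsilon$. We shall shrink $\varepsilon$ finitely many times in each argument. A point $\tau$ with $0<|\tau|<1$ is a geometric generic point of $T$.

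\begin{definition}
Let $P,R_1,\dots,R_n\in K^\circ[z]$ be monic, and put $\Pi=PR_1\cdots R_n$. Let $b_1,\dots,b_n$ be ratios of polynomials in $K^\circ[z]$ whose reductions are non-zero and prime to that of $\Pi$. Remove from the closed unit disc the residue classes containing a root of one of these numerators or denominators, and call the result $\Delta$. Remove also the residue classes containing a root of $\Pi$, and call the result $\Delta'$. The formula
\[
u_j=x_j\,b_j\,R_j/P
\]
and the chart define a map $f\colon\Delta'\to U_\tau$. We call $(P,R,b)$ a \emph{disc} if all the functions $P\cdot(g_k\circ f)$ extend analytically to $\Delta$. Its \emph{winding} is the vector $m\in\ZZ^n$ with $m_j=\deg R_j-\deg P$.
\end{definition}

Thus a disc is a meromorphic map from $\Delta$ to $U_\tau$ with boundary in the chart. Its germs at the zeros of $P^h\cdot(H\circ f)$ form a configuration. Comparing $H$ and $\varrho$ with their dominant monomials on $\TT$, we see that $\deg Q$ depends only on $\deg P$ and $m$, and that
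\begin{equation}\label{eq:winding}
\sum_c\ord_c\varrho(\gamma_c)=\sum_jm_j.
\end{equation}

\begin{lemma}\label{lem:notwig}
Let $f$ be a disc in the central fibre. If $f$ has no pole in a residue class of $\Delta$, then no $u_j\circ f$ has a zero in that class. In particular, every root of $R_j$ is congruent modulo $\fm$ to a root of $P$.
\end{lemma}

\begin{proof}
Let $\Delta''$ be the union of $\Delta'$ and the given class. Then $\cO(\Delta'')=K\langle z,1/\chi\rangle$ for some $\chi\in\CC[z]$, so the $\partial_j$ act on this ring coefficientwise. The map $f$ is a $\CC$-morphism $\Spec\cO(\Delta'')\to U$. Its source is a Dedekind scheme whose generic point maps to $U^\circ$, so it lifts to a resolution of $U$, where $\Omega$ is regular. Hence
\[
\varphi_j=f^*\Omega\,(\partial_1,\dots,\partial_{j-1},\partial_z,\partial_{j+1},\dots,\partial_n)
\]
lies in $\cO(\Delta'')$.

On $\Delta'$ we have $\partial_k\log u_l\equiv\delta_{kl}$ modulo $\fm$, and $\|\partial_z\log u_l\|\le1$. By \eqref{eq:omega}, $\varphi_j$ has norm at most $1$, and its reduction is the logarithmic derivative of the reduction of $b_jR_j/P$. The residue of this derivative at the given class is the number of zeros of $u_j\circ f$ there. It vanishes, because the reduction of an element of $\cO(\Delta'')$ has no pole at that class.
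\end{proof}

\subsection{Two families of discs}
Fix $\varepsilon_0\in|K^*|$ with $\varepsilon_0<1$. Let $\BB$ be the polydisc of $n$-tuples $b$ of polynomials of degree less than $L$ with $\|b_j-1\|\le\varepsilon_0$. We use $b$ to perturb the boundary condition. We shall need two spaces $\cS$ of discs, each lying over $\Lambda\times\BB$ for a smooth irreducible affinoid $\Lambda$.

\smallskip
\emph{Family I.} Fix $e_1,\dots,e_k\ge1$ and $m\in\ZZ^n$. Let $\Lambda=\{|\tau|\le\varepsilon,\ |a_i|\le1\}$ and $P=\prod(z-a_i)^{e_i}$. The space $\cS$ parametrises the discs $(P,R,b)$ of winding $m$ with $b\in\BB$.

\smallskip
\emph{Family II.} Fix $a_1,\dots,a_k\in K^\circ$ with distinct residues, and fix $m_1,\dots,m_k\in\ZZ^n$. Put $P_i=(z-a_i)^{e_i}$. Let $\Lambda$ be the set of $(\tau,\sigma,\sigma')$ with $|\tau|\le\varepsilon$, $|\sigma|,|\sigma'|\le1$ and
\[
\Big|\sigma\prod_{l\ne i}(a_i-a_l)^{m_{lj}}+\sigma'\Big|=1\qquad\text{for all }i,j.
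\]
The space $\cS$ parametrises the $k$-tuples of discs $(P_i,R^{(i)},b^{(i)})$ of windings $m_i$ with
\[
b^{(i)}_j=b_j\Big(\sigma\prod_{l\neq i}\frac{R^{(l)}_j}{P_l}+\sigma'\Big),\qquad b\in\BB.
\]
The configuration of such a tuple is the union of the $k$ configurations. This family interpolates between one disc with $k$ poles and $k$ unrelated discs.

\smallskip
In either family we may also fix $\tau$ or some of the $a_i$.

\begin{proposition}\label{prop:structure}
For $L$ large and $\varepsilon$ small, the following hold in both families.
\begin{itemize}
\item[(i)] For each disc, every root of $R_j$ is congruent to a root of $P$. The space $\cS$ is an affinoid, finite over $\Lambda\times\BB$.
\item[(ii)] Give $\cS$ its reduced structure, and let $Z_\Lambda$ be the pull-back of $Z$ to $\Lambda$. Then truncation is a smooth map $\cS\to Z_\Lambda$ of relative dimension $\dim\BB-d_Z$.
\end{itemize}
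The same holds if further coefficients of $b$, in degrees $L$ and above, are included among the parameters $\Lambda$.
\end{proposition}

\begin{proof}
(i) The coprimality conditions say that certain resultants are units. They define an affinoid of data $(\lambda,b,R)$. The principal part of $P\cdot(g_k\circ f)$ along $\Pi$ is a series in the $z^i\Pi^{-j}$, with $0\le i<\deg\Pi$ and $j\ge1$, whose coefficients are analytic in the data. The space $\cS$ is their common zero locus, so it is an affinoid.

The assertion about roots says that the remainder of $P^{\deg R_j}$ on division by $R_j$ has coefficients in $\fm$. By Lemma~\ref{lem:notwig} it holds for $\tau=0$. The locus in $\cS$ where a given coefficient has absolute value $1$ is an affinoid on which $\tau$ has no zero, so $|\tau|$ is bounded below on it. Hence the assertion holds for small $\varepsilon$. It follows that the reduction of $\cS$ is finite over that of $\Lambda\times\BB$. A map of affinoids with finite reduction is finite \cite[6.3.5, Theorem 1]{BGR}.

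(ii) The truncation is analytic in the data, by Weierstrass preparation. Let $\cS'$ be the space of pairs consisting of data $(\lambda,b,R)$ and a point $\zeta\in Z_\Lambda$ over $\lambda$, such that the $G'$ of $\zeta$ agrees modulo $Q^{M+1}$ with the one given by the data.

We claim that $\cS'\to Z_\Lambda$ is smooth if $L\ge(M+1)\deg Q$. It suffices to check that, for fixed $\lambda$ and $Q$, the map $(b,R)\mapsto G'\bmod Q^{M+1}$ is a submersion. Varying $b_j$ gives all multiples of $G'_j$, at all roots of $Q$ at once. Modulo these multiples, varying $R_j$ gives everything. In Family II, a variation of $R^{(l)}$ changes the other discs only by such multiples, so the same argument applies. The relative dimension is
\[
\dim\BB+n\deg P+\sum_jm_j-n(M+1)\deg Q,
\]
where $P=\prod P_i$ and $m=\sum m_i$ in Family II. By \eqref{eq:winding} this equals $\dim\BB-d_Z$.

It remains to see that $\cS\to\cS'$ is a local isomorphism. For a point of $\cS'$ near the image of a given disc, consider the equation
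\[
Q^{-M-1}\Phi(G',G''+Q^M\eta)=0,\qquad\eta\in\cO(\Delta)^{N-n}.
\]
Here $G'$ comes from the data, and $G''$ is the polynomial of least degree that represents the corresponding entry of $\zeta$. As in \eqref{eq:newton}, the left side is a polynomial in $\eta$ with coefficients in $\cO(\Delta)$, depending analytically on the point of $\cS'$. At the given disc its derivative in $\eta$ is the unit $\widetilde H/Q$. By the implicit function theorem there is a unique nearby solution, and it is analytic in the parameters. It agrees with the chart on $\Delta'$, because $u$ is \'etale. This gives a local inverse. In Family II, do this for each of the $k$ discs.
\end{proof}

\subsection{Counting}
Let $Z'$ be one of the cycles of \S\ref{sec:cycles}, and let $\cS(Z')$ be its pull-back to $\cS$. When $Z'=Z(p_1,\dots,p_k)$ we fix $\tau=0$. By Proposition~\ref{prop:structure}, $\cS(Z')$ is finite over $\Lambda\times\BB$ and has the same pure dimension. So it has a \emph{degree}, which is the sum of the local degrees over any point.

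\begin{lemma}\label{lem:degree}
Fix $\lambda\in\Lambda$, and let $b\in\BB$ be general. Every point $\xi$ of $\cS(Z')$ over $(\lambda,b)$ maps to a general point of a good stratum, and $b$ is a system of coordinates at $\xi$ on the preimage of that stratum. The local degree at $\xi$ is the multiplicity of the stratum in the fibre of $Z'$ over $\lambda$.
\end{lemma}

\begin{proof}
The preimage of a subset of dimension less than $d_Z$ has dimension less than $\dim\BB$, so a general $b$ avoids its image. The preimage of the closure of a good stratum is finite over $\BB$ and of the same dimension, hence generically \'etale. The last assertion is the associativity formula for multiplicities.
\end{proof}

\section{Theta series}\label{sec:theta}

Take Family I with $k=1$, $a_1=0$ and winding $m$. For $p\in\Sk$, let $\nu(p,m)$ be the degree of $\cS(Z(p))$. Let $\nu^\gen(m)$ be the degree of $\cS(Z_1^\gen)$.

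By Lemma~\ref{lem:degree}, $\nu(p,m)$ is the weighted number of discs with contact $p$ at $0$, winding $m$ and a given general $b$. So it does not depend on the bound $e_1$ for the pole. These degrees do not depend on $L$, by the last sentence of Proposition~\ref{prop:structure}. Define
\[
\vartheta_p=\sum_m\nu(p,m)\,q^m,\qquad W=\sum_m\nu^\gen(m)\,q^m.
\]
Since $m_j\ge-e_1$, both series lie in $(q_1\cdots q_n)^{-e_1}\ZZ[\![q_1,\dots,q_n]\!]$, where $e_1=r$ for $W$. Lemma~\ref{lem:notwig} gives $\vartheta_0=1$.

\begin{lemma}\label{lem:leading}
For $i=1,\dots,n$, let $\mu_i=(\ord_{E_i}u_1,\dots,\ord_{E_i}u_n)$. The $\mu_i$ form a basis of $\ZZ^n$, and $q^{-\mu_i}\vartheta_{E_i}$ is a power series with constant term $1$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:coordinates}(iii). On a disc with contact $E_i$ at $0$, the function $u_j$ has order $\mu_{ij}$ at $0$ and no other pole. So $m_j\ge\mu_{ij}$. If $m=\mu_i$, then $u_j=x_jb_jz^{\mu_{ij}}$. This formula does define a disc: it lies in the polydisc $\{|s_j|<1\}$ around $o$, where $s_i$ is a unit times $z$ and the other $s_j$ do not vanish. It has no free points, so its weight is $1$.
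\end{proof}

\subsection{Products}
Consider the part of Family I where the $a_i$ have distinct residues. There $\cS$ splits into open and closed pieces, indexed by the windings $m_1,\dots,m_k$ in the residue classes of $a_1,\dots,a_k$. These satisfy $\sum m_i=m$.

\begin{proposition}\label{prop:product}
The piece of $\cS(Z(p_1,\dots,p_k))$ with windings $m_1,\dots,m_k$ has degree $\prod\nu(p_i,m_i)$. The corresponding piece of $\cS(Z_k^\gen)$ has degree $\prod\nu^\gen(m_i)$. Hence the total degrees are the coefficients of $q^m$ in $\vartheta_{p_1}\cdots\vartheta_{p_k}$ and in $W^k$ respectively.
\end{proposition}

\begin{proof}
Use Family II, with $\tau=0$ in the first case and a fixed small $\tau\neq0$ in the second. By Lemma~\ref{lem:degree}, its degree is the weighted number of points over $(\sigma,\sigma',b)$, for any $(\sigma,\sigma')$ and general $b$.

At $(\sigma,\sigma')=(1,0)$, all $k$ discs have the same functions $u_j=x_jb_j\prod_iR^{(i)}_j/P_i$. The extension condition is local on each residue class, so these points are the discs in the given piece of Family I. At $(0,1)$ we have $b^{(i)}=b$, and the $k$ discs are independent. Since weights are multiplicative, the count is the stated product.
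\end{proof}

For $p\in\Sk$ with $r\,p(D)\le e$, let $\Sigma_p$ be the stratum of the central fibre with $P=z^e$, contact $p$ at $0$, and no free points.

\begin{proposition}\label{prop:linear}
There are non-negative integers $\alpha_p$ and $c_p$ such that
\[
\vartheta_{p_1}\cdots\vartheta_{p_k}=\sum_{r\,p(D)\le e_1+\dots+e_k}\alpha_p\,\vartheta_p,\qquad W=\sum_{p(D)\le1}c_p\,\vartheta_p.
\]
\end{proposition}

\begin{proof}
Let $\alpha_p$ be the multiplicity of $\Sigma_p$ in the fibre of $Z(p_1,\dots,p_k)$ over $a=0$. By factorisation, a good stratum with contact $p$ at $0$ occurs in this fibre with multiplicity $\alpha_p$ times its weight. Compute the degree of $\cS(Z(p_1,\dots,p_k))$ at $a=0$ by Lemma~\ref{lem:degree}. The result is $\sum_p\alpha_p\nu(p,m)$. Comparing with Proposition~\ref{prop:product} gives the first formula.

Let $c_p$ be the multiplicity of $\Sigma_p$ in the fibre of $Z_1^\gen$ over $\tau=0$, $a_1=0$. By factorisation and the definition of the weights, a good stratum with contact $p$ at $0$ occurs with multiplicity $c_p$ times its weight. Computing the degree at $\tau=0$ gives $\nu^\gen(m)=\sum_pc_p\nu(p,m)$.
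\end{proof}

\subsection{The quantum period}

\begin{proposition}\label{prop:period}
$N_\delta=\CT(W^\delta)$ for all $\delta\ge1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:product}, $\CT(W^\delta)$ is the degree of $\cS(Z_\delta^\gen)$ in Family I with $m=0$. Fix a small $\tau\neq0$. The fibre $Y_\tau$ is abstractly isomorphic to a very general complex fibre, so Section~\ref{sec:count} applies to it, with the same numbers $N_\delta$. We compute the degree at a general $a$ and a general \emph{constant} $b$. Let $x_b$ be the point of the chart with $u_j=x_jb_j$. It is a general point of $Y_\tau$.

\emph{Step 1: the discs over $(a,b)$ are the maps $f\colon\PP^1\to Y_\tau$ with $f(\infty)=x_b$ and $f^*D_\tau\le\sum a_i$.} For a disc we have $|u_j|=|x_j|$ on $|z|>1$, so the chart extends it to such a map.

Conversely, let $f$ be such a map, and write $u_j\circ f=x_jb_jR_j/P$ with $R_j$ monic. Suppose first that the $R_j$ have coefficients in $K^\circ$. The map $f$ agrees with the chart near $\infty$, hence on the connected set $\Delta'\cup\{|z|>1\}$. So it is a disc. Otherwise, rescale $z$ so that the largest root of the $R_j$ has absolute value $1$. We obtain a disc of Family I with all $a_i\in\fm$ and with a root of some $R_j$ outside $\fm$. This contradicts Proposition~\ref{prop:structure}(i).

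\emph{Step 2: such an $f$ lies in $\cS(Z_\delta^\gen)$ if and only if it is counted by $N_\delta$.} The curves counted by $N_\delta$ lie in it, by Lemma~\ref{lem:general}(ii).

Conversely, let $f\in\cS(Z_\delta^\gen)$. Then $f$ is the limit of a one-parameter family of discs $f_\sigma$ that lie in the smooth locus and meet $D_\tau$ transversally at each $a_i(\sigma)$. Suppose that $f$ has no pole at $a_i$. Then $(P:G)$ is a rational map on $\Spec K[\![\sigma,z-a_i]\!]$. It is undefined only at the origin, where its base ideal has order $r$ along $\sigma=0$. Resolving it gives a connected rational cycle of degree $1$ through $f(a_i)$. So $f(a_i)\in\Xi$, which contradicts Lemma~\ref{lem:general}(i).

Hence $f^*D_\tau=\sum a_i$, and the family has no base points. Near $\sigma=0$ it is a morphism from a smooth surface, and the preimage of the singular locus is finite. By purity \cite[Lemma 2.4.1]{AV} it lifts to the orbifold, and so does $f$.

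\emph{Step 3: each local degree is $1$.} A tangent vector to the fibre of $\cS$ at $f$ is a first-order deformation of $f$ that fixes $f(\infty)$ and $f^*D_\tau$. It vanishes by Lemma~\ref{lem:general}(ii). So the finite map from the reduced space $\cS(Z_\delta^\gen)$ is unramified at $f$. Since the dimensions agree, it is a local isomorphism there.
\end{proof}

\subsection{Jacobians}

\begin{proposition}\label{prop:jacobian}
For $p_1,\dots,p_n\in\Sk$, the series
\[
J=\det\Big(q_j\frac{\partial\vartheta_{p_i}}{\partial q_j}\Big)
\]
is a finite $\CC$-linear combination of the $\vartheta_p$.
\end{proposition}

\begin{proof}
The coefficient of $q^m$ in $J$ is
\[
J_m=\sum_{m_1+\dots+m_n=m}\det(m_1,\dots,m_n)\prod_i\nu(p_i,m_i).
\]
We realise $J_m$ as a residue, and then compute this residue by letting the poles collide.

Take Family I with winding $m$ and $P=z\prod_{i=1}^n(z-a_i)^{e_i}$. Take the cycle $\cS(Z(0,p_1,\dots,p_n))$, with the point of contact $0$ fixed at $z=0$. Over $a_1\cdots a_n\neq0$ there is an evaluation map $\ev\colon f\mapsto f(0)$ from this cycle to $U$. It factors through $Z$. Let $\Psi$ be the trace of $\ev^*\Omega$ to $\Lambda\times\BB$, taken with weights. It is a closed meromorphic $n$-form.

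The form $\Psi$ has poles only along $a_1\cdots a_n=0$. Indeed, at any other codimension one point of the normalised cycle, $\ev$ lifts to a resolution of $U$, so $\ev^*\Omega$ is regular there; and traces of regular forms are regular. Let $\Res\Psi$ be the coefficient of $\rmd a_1\wedge\dots\wedge\rmd a_n/(a_1\cdots a_n)$ in the Laurent expansion of $\Psi$ in $a$. This is a function on $\BB$. It is constant, because $\Psi$ is closed.

\emph{First computation.} Fix a general $b$, and work over the Gauss point of the polydisc $\Lambda$. There $0,a_1,\dots,a_n$ have distinct residues. By Lemma~\ref{lem:notwig} the winding in the class of $0$ vanishes. On the piece with windings $m_1,\dots,m_n$, the point $f(0)$ therefore lies in the chart, and
\[
u_j(f(0))=x_j\prod_i(-a_i)^{m_{ij}}\cdot(1+\varphi_j),\qquad|\varphi_j|<1.
\]
Finite extensions of the completed field of the Gauss point are unramified, since its value group is divisible and its residue field has characteristic zero. So the derivations $a_i\,\partial/\partial a_i$ extend to them without increasing absolute values. By \eqref{eq:omega}, the coefficient of $\bigwedge\rmd a_i/a_i$ in $\ev^*\Omega$ is $\det(m_1,\dots,m_n)$ plus a term of absolute value less than $1$. Summing over the pieces and using Proposition~\ref{prop:product}, we get
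\begin{equation}\label{eq:res1}
\Res\Psi\equiv J_m\mod\fm.
\end{equation}

\emph{Second computation.} Complete at a point $(a,b)=(0,b^\circ)$ with $b^\circ$ general. Then $\Psi$ is the sum of the local traces at the points $\xi$ of the fibre. By Proposition~\ref{prop:structure}, Lemma~\ref{lem:degree} and factorisation, the cycle near $\xi$ is a product of two factors, counted with the weight $\wt(\xi)$ of the stratum of $\xi$. The first factor is $Z(0,p_1,\dots,p_n)$ near a general point $\zeta$ of some $\Sigma_p$. The second is smooth. The map $\ev$ is defined on the first factor.

The local trace can be formed along $(a,b')$, for any functions $b'$ that restrict to coordinates centred at $\xi$ on the reduced fibre $\{a=0\}$. Its residue does not depend on $b'$. To see this, take two choices $b'$ and $b''$. Use $(1-\sigma)b'+\sigma b''$, with $\sigma$ in the open subset of $\AA^1$ where these are still coordinates. The trace is then a closed form in all the variables, including $\sigma$. So its residue is constant in $\sigma$.

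Choose $b'$ compatible with the product. Then the local residue is $\wt(\xi)$ times a number that depends only on $\zeta$. On the first factor we may take for $b'$ algebraic functions that are \'etale coordinates on a dense open subset of $\Sigma_p$. Closedness then shows that this number is a constant $\beta_p\in K$ on that subset. It is independent of $m$. It is also independent of $M$, since increasing $M$ adds a smooth factor. Therefore
\begin{equation}\label{eq:res2}
\Res\Psi=\sum_{r\,p(D)\le\deg P}\beta_p\,\nu(p,m).
\end{equation}

Let $\bar\beta_p\in\CC$ be the coefficient of $x^0$ in $\beta_p$. Taking coefficients of $x^0$ in \eqref{eq:res1} and \eqref{eq:res2} gives $J=\sum_p\bar\beta_p\vartheta_p$.
\end{proof}

\section{Results}\label{sec:results}

\subsection{The algebraic mirror}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Theta$ be the $\CC$-span of the $\vartheta_p$. By Proposition~\ref{prop:linear} it is a ring containing $W$. By the same proposition and \eqref{eq:growth}, the monomials of degree at most $k$ in finitely many given elements of $\Theta$ span a space of dimension $O(k^n)$. So any $n+1$ elements of $\Theta$ are algebraically dependent.

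By Lemma~\ref{lem:leading}, there are Laurent monomials $y_1,\dots,y_n$ in $\vartheta_{E_1},\dots,\vartheta_{E_n}$ such that each $y_j/q_j$ is a power series with constant term $1$. Then $\ZZ[\![q]\!]=\ZZ[\![y]\!]$, and the $y_j$ generate the same field as the $\vartheta_{E_i}$. The $y_j$ are algebraically independent, so every element of $\Theta$ is algebraic over $\CC(y)$. In particular $A=(y_1\cdots y_n)^rW\in\ZZ[\![y]\!]$ is algebraic.

Let $J$ be the Jacobian of $\vartheta_{E_1},\dots,\vartheta_{E_n}$, and put
\[
B=\det\Big(\frac{\partial\log q_i}{\partial\log y_j}\Big)=\pm\frac{\vartheta_{E_1}\cdots\vartheta_{E_n}}{J}.
\]
Then $B\in\ZZ[\![y]\!]$ and $B(0)=1$. By Proposition~\ref{prop:jacobian}, $B$ is algebraic. Since $A$ and $B$ have rational coefficients, they are algebraic over $\QQ(y)$. The change of variables formula for formal residues gives $\CT_q(W^\delta)=\CT_y(BW^\delta)$. The theorem now follows from Propositions~\ref{prop:count} and~\ref{prop:period}.
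\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:period}]
The algebraic power series $A$ and $B$ are regular functions on an affine \'etale neighbourhood of $0\in\AA^n$. Let $V$ be the complement of $\{y_1\cdots y_nB=0\}$ in it. Take $\omega=B\bigwedge\rmd y_j/y_j$, and let $\Gamma$ be a small torus $\{|y_j|=\mathrm{const}\}$. This gives the integral formula, which exhibits $\widehat G_X$ as a period of the family $V\smallsetminus\{tW=1\}$.

In the series $B/(1-tA)$, keep the terms whose exponents in $y$ are all divisible by $r$, and replace $y_j^r$ by $y_j$. The result is an algebraic power series in $n+1$ variables with diagonal $\widehat G_X$. The diagonal of an algebraic power series is the diagonal of a rational function in twice as many variables \cite[Theorem 6.2]{DLi}.
\end{proof}

\begin{example}
If $(Y,D)$ is a toric pair, we may take the $u_j$ to be characters. They have no zeros on $U$, so the winding of a disc is determined by its contact. Each $\vartheta_p$ is then a monomial. Hence $y=q$, $B=1$ and $W$ is a Laurent polynomial, and our formula takes the shape of the classical periods used in \cite{CCGGK,OP}.
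\end{example}

\subsection{Maximally unipotent monodromy}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
We make finite base changes and shrink $T$ freely.

For rational $c<1$ close to $1$, the pairs $(X_\tau,cS_\tau)$ are K-stable \cite[Theorem 2.10]{ADL}. By properness of K-moduli \cite{LXZ}, they extend to a family $(\fY,c\fD)$ of klt log Fano pairs over $T$. The fibres are reduced and irreducible, so $K_{\fY/T}+\fD\sim0$. Hence $\fD$ is $\QQ$-Cartier and relatively ample. The central fibre $Y$ is klt, and the log canonical threshold of the integral divisor $D$ exceeds $c$. These thresholds satisfy the ascending chain condition \cite{HMX}. So $(Y,D)$ is log canonical if $c$ was chosen close enough to $1$. It remains to check Definition~\ref{def:maximal}(iii).

By inversion of adjunction, $(\fY,\fD+Y)$ is log canonical. Let $(\fY',\fD'+Y'+\dots)$ be a crepant dlt modification, where $\fD'$ and $Y'$ are the strict transforms \cite[Theorems 4.9 and 1.34]{K2}. Adjunction gives a dlt pair $(\fD',\Delta)$ and an $n$-form $\eta$ on $\fD'$ with divisor $-\Delta$. The divisor $\Delta$ is non-zero. It lies over $0$, since the other fibres are plt.

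Let $\mathfrak S\to T$ be a semistable model of $\fD'\to T$. The form $\eta$ is logarithmic on $\mathfrak S$, and $\tau^{-1}\eta$ is not. So $\eta/(\rmd\tau/\tau)$ spans the one-dimensional piece $F^{n-1}$ of the limit mixed Hodge structure on $H^{n-1}$. The Jordan block of size $n$ means that $\mathrm{Gr}^W_{2n-2}\neq0$. This piece has type $(n-1,n-1)$, so $F^{n-1}$ surjects onto it. The surjection is given by residues at the points where $n$ components of the central fibre meet \cite{Ste}. Hence $\eta$ has non-zero residue at such a point.

A monomial valuation of rational rank $n$ at that point has log discrepancy zero for $(\fD',\Delta)$. So this dlt pair has a zero-dimensional stratum, and therefore so does the dlt pair on $\fY'$. By \cite[Theorem 4.40]{K2}, all minimal strata over $0$ have the same dimension, and $Y'$ contains one of them. The pair obtained on $Y'$ by adjunction is a crepant dlt model of $(Y,D)$. This gives (iii).
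\end{proof}

\subsection{Threefolds}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
By Sano's theorem \cite[Theorem 1.3]{San}, a terminal Fano threefold together with an anticanonical divisor with isolated singularities deforms to a quasi-smooth pair. Isolated quotient singularities of threefolds are rigid, so this is a deformation of $\cX$. We may therefore assume that $S\in|-K_X|$ is the coarse space of a smooth divisor $\cS\subset\cX$. Then $S$ is a K3 surface with a singularity of type $A_{r_i-1}$ at each singular point of $X$, and $X\smallsetminus S$ is smooth and affine.

By the Lefschetz theorem, $H^2(X;\QQ)$ injects into $H^2(S;\QQ)$. Its orthogonal complement $\mathsf T$ has rank $22-\rho-\sum(r_i-1)\ge5$ and signature $(2,\ast)$. By Meyer's theorem, $\mathsf T$ contains a non-zero rational isotropic vector $e$.

We follow Beauville's argument for the smooth case \cite{Bea}. We have $T_\cX(-\log\cS)\simeq\Omega^2_\cX(\log\cS)$. The group $H^2$ of this sheaf is a Hodge piece of $H^4(X\smallsetminus S)=0$. So deformations of $(\cX,\cS)$ are unobstructed. They are algebraisable, because $-K_X$ is ample. Consider the residue sequence
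\[
0\longrightarrow\Omega^2_\cX\longrightarrow\Omega^2_\cX(\log\cS)\longrightarrow\Omega^1_\cS\longrightarrow0.
\]
It shows that the image of $H^1(T_\cX(-\log\cS))$ in $H^1(T_\cS)\simeq H^{1,1}(S)$ is the kernel of the Gysin map, which is $\mathsf T^{1,1}$. So $(\cX,\cS)$ lies in an algebraic family whose period map to the period domain of $\mathsf T$ is a submersion.

After a finite cover of the base, we obtain a map to a smooth arithmetic quotient of this domain. This map is algebraic by Borel's theorem \cite{Bor}, so its image contains a dense Zariski open set. Choose a rational vector $e'\in e^\perp$ with $(e',e')>0$. A suitable toroidal compactification has a boundary divisor over the cusp $e$ whose monodromy logarithm is a non-zero multiple of
\[
\mathsf N(\alpha)=(\alpha,e)\,e'-(\alpha,e')\,e.
\]
We have $\mathsf N^2\neq0$. Take a curve that is transverse to this divisor and meets the open set above, and lift a finite cover of it to the base of the family. We get a family of plt pairs over a punctured curve whose monodromy has a Jordan block of size $3$. Theorem~\ref{thm:monodromy} applies.
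\end{proof}

The inequality in Theorem~\ref{thm:threefolds} was used only to find the vector $e$. The conclusion therefore holds whenever $\mathsf T$ is isotropic over $\QQ$.

\end{document}
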